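# The Brunn–Minkowski inequality and Minkowski's theorem in hyperbolic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the volume radius of an intersection of horoballs in $\mathbb H^n$ is a concave function of the support numbers. This gives a sharp Brunn–Minkowski inequality for horospherically convex bodies in every dimension, and we determine its equality cases. We deduce a complete solution of the prescribed surface area measure problem, with necessary and sufficient conditions and uniqueness. We also obtain a horocyclic Brunn–Minkowski inequality for such bodies in every dimension, and the volume inequality conjectured by Li and Xu for the hyperbolic $p$-sum $K+_pL$.

## 1. Introduction

Let $n\ge2$ and $m=n-1$. In the hyperboloid model, with points $x=(x_0,\vec x)$, the Busemann function of $\xi\in S^m$ is $b_\xi(x)=\log(x_0-\vec x\cdot\xi)$. Its sublevel sets are horoballs. For a compact set $K$ and a bounded function $u:S^m\to\mathbb R$, put
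$$u_K(\xi)=\max_K b_\xi,\qquad K[u]=\{x: b_\xi(x)\le u(\xi)\text{ for all }\xi\}.$$
A **body** will mean a horospherically convex body, that is, a compact intersection of horoballs with nonempty interior. Every body satisfies $K=K[u_K]$. A **lens** is a body that is the intersection of two horoballs. Its axis is the geodesic joining their ideal points. Define
$$(1-\lambda)K+\lambda L:=K[(1-\lambda)u_K+\lambda u_L].$$
This operation commutes with isometries.

We write $|K|$ for volume and $|\partial K|$ for surface area. The **volume radius** $r(K)$ is the radius of a ball of volume $|K|$, and $A_r$ is the area of a sphere of radius $r$. Almost every boundary point of a body lies on exactly one supporting horosphere. The **surface area measure** $S_K$ on $S^m$ is the image of area on $\partial K$ under the map to the ideal point of that horosphere.

### Previous results

For geodesic interpolation in $\mathbb H^n$, the Brunn–Minkowski inequality holds only with distortion factors that decay with distance [CMS]. Assouline and Klartag [AK] removed these factors in $\mathbb H^2$ by interpolating along horocycles, and left higher dimensions open. Assouline extended their theorem to complex hyperbolic space and to other magnetic systems [A1, A2]. These results do not give an undistorted inequality in $\mathbb H^n$ for $n\ge3$.

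Li and Xu [LX], building on [GST, ACW], developed a horospherical Brunn–Minkowski theory. They conjectured sharp inequalities for it and proved special cases. Sharp inequalities between the quermassintegrals of a single convex body are now known in full [WZ]. To my knowledge, no volume inequality that is sharp for all pairs of concentric balls was known for two general bodies when $n\ge3$.

The equation $S_K=\mu$ was solved up to a constant factor for smooth even data in [LX], and the factor was removed in [C]. Li, Wan and Xu [LWX] solved it up to a factor for even discrete measures, and posed the problem of finding necessary and sufficient conditions. Uniqueness was known for constant density [LX].

### New results

**Theorem 1 (Brunn–Minkowski inequality).** *The function $u\mapsto r(K[u])$ is concave on the convex set of bounded $u$ with $K[u]\neq\emptyset$. In particular, for bodies $K,L\subset\mathbb H^n$ and $0<\lambda<1$,*
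$$r\big((1-\lambda)K+\lambda L\big)\ \ge\ (1-\lambda)\,r(K)+\lambda\, r(L). \tag{1}$$
*Equality holds if and only if $K=L$, or $K,L$ are concentric balls, or $K,L$ are lenses that differ by a translation along their common axis.*

With linear functions in place of Busemann functions, (1) is exactly the classical Brunn–Minkowski inequality.

**Theorem 2 (Minkowski's theorem).** *A nonzero finite Borel measure $\mu$ on $S^m$ is the surface area measure of a body if and only if one of the following holds:*

1. *every atom of $\mu$ has mass less than $\frac12\mu(S^m)$;*
2. *$\mu$ consists of two atoms of equal mass.*

*In the first case the body is unique. In the second it is a lens, unique up to translation along its axis.*

For the next result, let $[K:L]_\lambda$ be the set of points $\gamma(\lambda)$, where $\gamma(0)\in K$, $\gamma(1)\in L$, and $\gamma$ is a constant-speed planar arc of constant geodesic curvature at most $1$. Thus $\gamma$ is an arc of a geodesic, a hypercycle or a horocycle. Constant curves are allowed.

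**Theorem 3 (horocyclic inequality).** *For bodies $K,L\subset\mathbb H^n$ we have $[K:L]_\lambda\supset(1-\lambda)K+\lambda L$. Hence $r([K:L]_\lambda)\ge(1-\lambda)r(K)+\lambda r(L)$.*

The $p$-sum of Li and Xu is $a\cdot K+_pb\cdot L=K[\frac1p\log(ae^{pu_K}+be^{pu_L})]$.

**Corollary 4.** *For bodies $K,L$, all $p>0$ and all $a,b\ge1$,*
$$e^{p\,r(a\cdot K+_pb\cdot L)}\ge a\,e^{p\,r(K)}+b\,e^{p\,r(L)},$$
*with equality exactly for concentric balls.*

**Scope.** Li and Xu conjecture this last inequality for $\frac12\le p\le2$ and all $a,b\ge0$ with $a+b\ge1$, and also for modified quermassintegrals. We do not settle those remaining cases. Theorem 3 concerns bodies, so it does not contain the planar theorem of [AK], which holds for Borel sets with $\sinh(r/2)$ in place of $r$.

**Method.** The facets of an intersection of horoballs are Euclidean convex sets. Applying the Euclidean Brunn–Minkowski inequality to them bounds a third derivative of the volume, as in Alexandrov's polytope method and its Bochner interpretation [SvH]. In Euclidean space one then concludes by homogeneity, which is unavailable here. We instead follow the parallel polytopes from the moment they emerge from a point, in the spirit of Bol and Hadwiger. The Hessian of the volume satisfies a Riccati inequality along this family, and the hyperbolic isoperimetric inequality closes the comparison with balls.

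## 2. Preliminaries

We have $|\nabla b_\xi|=1$ and $\operatorname{Hess}b_\xi(v,v)=|v|^2-db_\xi(v)^2$. Thus $b_\xi$ is convex, and the domain in Theorem 1 is convex. In the Poincaré model horoballs are Euclidean balls of bounded radius, so a nonempty intersection of horoballs without interior is a point.

Suppose $K[u]$ contains a ball of radius $\delta>\varepsilon$. By convexity, geodesic contraction towards its centre with ratio $(\delta-\varepsilon)/(\delta+\varepsilon)$ maps $K[u+\varepsilon]$ into $K[u-\varepsilon]$. So $K[u]$ depends continuously on $u$, in the Hausdorff metric, as long as it is a body. The same estimate holds for finite intersections of horoballs.

We use three standard facts.

- Surface area is monotone under inclusion of convex bodies.
- The isoperimetric inequality $|\partial K|\ge A_{r(K)}$ holds, with equality only for balls [BZ, §10].
- $S_K$ is weakly continuous in $K$. This follows in the Klein model from weak continuity of the Euclidean support measures [S, §4.2].

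For continuous $u$ such that $K=K[u]$ is a body,
$$u_K=u\ \text{ on }\operatorname{supp}S_K,\qquad K=\bigcap_{\xi\in\operatorname{supp}S_K}\{b_\xi\le u(\xi)\}. \tag{2}$$
The first assertion holds because every boundary point lies on some horosphere $\{b_\xi=u(\xi)\}$. For the second, let $x\notin K$. The segments from $x$ to interior points of $K$ cross $\partial K$ in a set of positive area, and every supporting horoball at such a crossing excludes $x$.

## 3. Horospherical polytopes

Fix distinct $\xi_1,\dots,\xi_N$ with $N\ge2$, and write $b_i=b_{\xi_i}$. For $h\in\mathbb R^N$ let
$$P(h)=\{x:b_i(x)\le h_i\text{ for all }i\},\qquad \Sigma_i=\{b_i=h_i\},\qquad F_i=P(h)\cap\Sigma_i.$$
The set $\mathcal D$ of those $h$ for which $P(h)$ has interior is open and convex. On it put
$$V=|P(h)|,\qquad a_i=\mathcal H^m(F_i),\qquad A=\sum_i a_i,\qquad e_{ij}=\mathcal H^{m-1}(F_i\cap F_j)\quad(i\neq j).$$

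Use an upper half-space model in which $\xi_i=\infty$ and $\Sigma_i$ has height $1$. The $j$-th horoball is a Euclidean ball tangent to $\mathbb R^m$ at some point $z_j$. It cuts $\Sigma_i$ in a ball of some radius $\rho_{ij}>0$, and its own diameter is $1+\rho_{ij}^2$. The logarithm of this diameter is the length of the part of the geodesic $\xi_i\xi_j$ lying in both horoballs. Hence
$$1+\rho_{ij}^2=\frac{4e^{h_i+h_j}}{|\xi_i-\xi_j|^2},\qquad \rho_{ij}=\rho_{ji}=\cot\frac{\theta_{ij}}2, \tag{3}$$
where $\theta_{ij}$ is the angle between $\nabla b_i$ and $\nabla b_j$ on $\Sigma_i\cap\Sigma_j$.

Replacing $h$ by $h+\tau f$ moves $\Sigma_i$ to height $e^{-\tau f_i}$ and multiplies the $j$-th diameter by $e^{\tau f_j}$. Therefore
$$a_i(h+\tau f)=e^{m\tau f_i}\operatorname{vol}_m\bigcap_{j\ne i}B(z_j,R_j(\tau)),\qquad R_j(\tau)^2=(1+\rho_{ij}^2)e^{\tau(f_j-f_i)}-e^{-2\tau f_i}. \tag{4}$$
So $a_i$ is locally Lipschitz on $\mathcal D$. The coarea formula gives $\partial V/\partial h_i=a_i$, and hence $V\in C^{1,1}_{\rm loc}(\mathcal D)$.

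Call $h\in\mathcal D$ **regular** if, at every $x\in P(h)$, the gradients $\nabla b_i(x)$ with $x\in\Sigma_i$ are linearly independent. Near a regular $h$ the function $V$ is smooth: use a partition of unity and take these $b_i$ as some of the local coordinates. Moreover, each $F_i$ is then empty or has positive area. At regular points we discard the indices with $F_i=\emptyset$.

Write $h+t=(h_1+t,\dots,h_N+t)$ and $\hat\xi_i=(1,\xi_i)$. Call $h$ **generic** if $\sum\gamma_ie^{h_i}\ne0$ for every minimal linear dependence $\sum\gamma_i\hat\xi_i=0$. Almost every $h$ is generic, and genericity is invariant under $h\mapsto h+t$.

**Lemma 5.** *If $h$ is generic, only finitely many points $h+t\in\mathcal D$ are not regular.*

*Proof.* In terms of the Lorentz product, $e^{b_i(x)}=-\langle x,\hat\xi_i\rangle$ and $\nabla b_i=x-e^{-b_i}\hat\xi_i$. Put $\eta_i=e^{-h_i}\hat\xi_i$, and suppose $b_i(x)=h_i+t$ for all $i$ in a set $T$. The $\eta_i$, $i\in T$, are independent: otherwise, pairing a minimal dependence with $x$ would contradict genericity.

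If the gradients $x-e^{-t}\eta_i$ are dependent, it follows that $y=e^tx$ is an affine combination of the $\eta_i$. Also $\langle y,\eta_i\rangle=-e^{2t}$. If $(t',y')$ is another such pair for the same $T$, then $-e^{2t}=\langle y,y'\rangle=-e^{2t'}$. So each $T$ contributes at most one value of $t$. ∎

At a regular point let $Q$ be the Hessian matrix of $V$, and $Q(f)$ its quadratic form. Put
$$\ell(f)=\sum a_if_i,\qquad \|f\|^2=\sum a_if_i^2,$$
$$E^+(f)=\frac12\sum_{i<j}\frac{e_{ij}}{\rho_{ij}}(f_i+f_j)^2,\qquad E^-(f)=\frac12\sum_{i<j}e_{ij}\rho_{ij}(f_i-f_j)^2.$$
A dot denotes the derivative along $t\mapsto h+t$.

**Lemma 6.** *At a regular point, $Q_{ij}=e_{ij}/\sin\theta_{ij}$ for $i\ne j$, and $Q_{ii}=ma_i-\sum_je_{ij}\cot\theta_{ij}$. Moreover,*
$$Q(f)=m\|f\|^2+E^+(f)-E^-(f),\qquad \dot a_i=ma_i+\sum_j\frac{e_{ij}}{\rho_{ij}}, \tag{5}$$
$$\dot Q(f)\le\Big(1-\frac1m\Big)\sum_i\frac{(Qf)_i^2}{a_i}+m\|f\|^2-E^-(f). \tag{6}$$

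*Proof.* Primes denote $\tau$-derivatives at $0$ in (4). With $s=f_i+f_j$, $d=f_j-f_i$ and $\rho=\rho_{ij}$, differentiation gives
$$R_j'=\frac12\Big(\rho d+\frac s\rho\Big),\qquad R_j''=\frac{\rho d^2}4+\frac{sd-s^2}{2\rho}-\frac{s^2}{4\rho^3}.$$
Let $\alpha(\tau)$ be the Euclidean volume in (4). Then $\alpha'=\sum_je_{ij}R_j'$ and $(Qf)_i=a_i'=mf_ia_i+\alpha'$. This gives the entries of $Q$ and (5).

By the Euclidean Brunn–Minkowski inequality, $\alpha^{1/m}$ is a concave function of the radii. Hence
$$\alpha''\le\Big(1-\frac1m\Big)\frac{\alpha'^2}{\alpha}+\sum_je_{ij}R_j''.$$
Since $a_i=e^{m\tau f_i}\alpha$, this becomes
$$a_i''-\Big(1-\frac1m\Big)\frac{a_i'^2}{a_i}\le ma_if_i^2+\sum_je_{ij}(2f_iR_j'+R_j'').$$
Using $2f_i=s-d$, we find
$$2f_iR_j'+R_j''=\frac{\rho sd}2-\frac{\rho d^2}4-\frac{s^2}{4\rho^3}.$$
Now sum over $i$. The terms $\rho sd/2$ cancel by antisymmetry, the terms $-\rho d^2/4$ add up to $-E^-(f)$, and the last terms are nonpositive. Finally, $\sum a_i''=\dot Q(f)$ by symmetry of the third derivatives of $V$. ∎

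## 4. Proof of concavity

Regard $r$ as a function of $V$, and put $c_*(V)=m\coth r/A_r$. The Hessian of $h\mapsto r(P(h))$ is $(Q-c_*\ell^2)/A_r$. We must show that this form is nonpositive.

We have
$$\frac{dc_*}{dV}+\Big(1+\frac1m\Big)c_*^2=\frac m{A_r^2},\qquad \Big(1+\frac1m\Big)c_*\ge\frac1V. \tag{7}$$
The first formula follows by differentiation. The second follows from $\cosh r\int_0^r\sinh^m\ge\sinh^{m+1}r/(m+1)$.

For a smooth positive function $c=c(V)$, define at regular points
$$M(f)=Q(f)-c\,\ell(f)^2,\qquad \Lambda=\max_{\|f\|=1}M(f).$$
We study $\Lambda$ along a generic line $h+t$. Between the nonregular times it is locally Lipschitz.

**Lemma 7.** *Suppose $\Lambda$ is differentiable at a regular time. Let $f$ be any maximizer, $\ell=\ell(f)$ and $g=f-\ell/A$. Then*
$$\begin{aligned}\dot\Lambda\le{}&-A\ell^2\Big[\frac{dc}{dV}+\Big(1+\frac1m\Big)c^2-\frac m{A^2}\Big]-E^+(g)\\&+\Lambda\Big[\Big(1-\frac1m\Big)\Lambda+\|g\|^2-\frac2mc\ell^2-\sum\dot a_if_i^2\Big].\end{aligned} \tag{8}$$

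*Proof.* The eigenvector equation is $(Qf)_i=(c\ell+\Lambda f_i)a_i$. Thus
$$\sum\frac{(Qf)_i^2}{a_i}=c^2\ell^2A+2c\Lambda\ell^2+\Lambda^2,\qquad \sum\dot a_if_i=\sum(Qf)_i=c\ell A+\Lambda\ell.$$
We have $\ell(g)=0$, $\|g\|^2=1-\ell^2/A$ and $E^-(g)=E^-(f)$. So the inequality $M(g)\le\Lambda\|g\|^2$ reads
$$m-E^-(f)\le \frac{m\ell^2}A+\Lambda\|g\|^2-E^+(g).$$
Differentiating the Rayleigh quotient at fixed $f$, and using $\dot V=A$, gives
$$\dot\Lambda=\dot Q(f)-\frac{dc}{dV}A\ell^2-2c\ell\sum\dot a_if_i-\Lambda\sum\dot a_if_i^2.$$
Insert (6) and the preceding formulas. ∎

Next we check that the appearance of new facets cannot increase $\Lambda$.

**Lemma 8.** *At a nonregular time $t_1$ on a generic line, the left limit $\Lambda(t_1-)$ exists, and $\limsup_{t\downarrow t_1}\Lambda(t)\le\Lambda(t_1-)$.*

*Proof.* By (5), each $a_i$ is nondecreasing. So the facets present just before $t_1$ are those in $I=\{i:a_i(t_1)>0\}$. Let $J$ index the additional facets present just after $t_1$. For $i\in J$, the set $F_i(t_1)$ is an intersection of Euclidean balls with zero volume, hence a single point $x_i$.

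*Case $n\ge3$.* Spheres in $\mathbb R^m$ with distinct centres meet in $\mathcal H^{m-1}$-null sets, so the $e_{ij}$ are continuous. Thus the $I\times I$ block of $M$ is continuous at $t_1$, and $\Lambda(t_1-)$ exists. For $i\in J$ put $\pi_i=\sum_je_{ij}$. As $t\downarrow t_1$, we have $\pi_i\to0$ and $a_i=o(\pi_i)$. We claim that, for some $\kappa>0$ and all $t>t_1$ close to $t_1$,
$$\sum_{i,j\in J}Q_{ij}f_if_j\le-\kappa\sum_{i\in J}\pi_if_i^2. \tag{9}$$

Let $Y$ be the gradient of the distance from an interior point of $P(h+t_1)$. Whenever $x_i\in\Sigma_j(t_1)$, the number $y_{ij}=\langle Y,\nabla b_j\rangle(x_i)$ is positive, by convexity of $b_j$. Choose $\eta>0$ smaller than all these numbers, and set $v_i=y_{ii}-\eta>0$.

For $t$ close to $t_1$, the condition $e_{ij}>0$ implies $x_i\in\Sigma_j(t_1)$. If also $j\in J$, then $x_j=x_i$, and so $v_j=y_{ij}-\eta$. Adding nonnegative terms for $j\in I$, we obtain
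$$\begin{aligned}\sum_{j\in J}Q_{ij}v_j&\le ma_iv_i+\sum_{j\ne i}e_{ij}\frac{(y_{ij}-\eta)-(y_{ii}-\eta)\cos\theta_{ij}}{\sin\theta_{ij}}\\&=\sum_{j\ne i}e_{ij}\Big(\langle Y,n_{ij}\rangle(x_i)-\frac\eta{\rho_{ij}}\Big)+o(\pi_i).\end{aligned}$$
Here $n_{ij}=(\nabla b_j-\cos\theta_{ij}\nabla b_i)/\sin\theta_{ij}$ is the outer unit normal of $F_i$ along $F_i\cap F_j$.

The outer normal integrates to zero over $\partial F_i\subset\mathbb R^m$. Hence $\sum_je_{ij}n_{ij}(x_i)=o(\pi_i)$, and the displayed expression is at most $-\kappa'\pi_i$ for some $\kappa'>0$. The off-diagonal entries of $Q$ are nonnegative, so the arithmetic–geometric mean inequality gives
$$\sum_{i,j\in J}Q_{ij}f_if_j\le\sum_{i\in J}\frac{f_i^2}{v_i}\sum_{j\in J}Q_{ij}v_j.$$
This proves (9).

Now fix $\Lambda'>\Lambda(t_1-)$ and consider $M-\Lambda'\|\cdot\|^2$. Its $I\times I$ block tends to a negative definite matrix. Its $J\times J$ block is at most $-\frac\kappa2\sum\pi_if_i^2$. The mixed entries in row $i\in J$ are $O(\pi_i)$. Since $\pi_i\to0$, Cauchy–Schwarz shows that the whole form is negative definite just after $t_1$.

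*Case $n=2$.* Each vertex with exterior angle $\theta$ contributes to $Q$ the form
$$q_\theta(u,v)=\frac{2uv-(u^2+v^2)\cos\theta}{\sin\theta},$$
evaluated at the values of $f$ on the two adjacent edges. The combinatorial type is constant between nonregular times, so both one-sided limits of $Q$ exist.

Two of the horocycles cannot be tangent, since the polytope has interior. By genericity, no four meet at a point. So regularity fails only at triple points. At such a point the three normals lie in an open half-plane. Call them $j,i,k$ in order, with consecutive angles $\theta,\theta'$.

The signed length cut from $\Sigma_i$ by $\Sigma_j$ and $\Sigma_k$ has derivative $1/\rho_{ij}+1/\rho_{ik}>0$. Thus the vertex $jk$ is replaced by a new edge $i$, and every index of $J$ arises in this way exactly once. A direct computation gives
$$q_\theta(f_j,f_i)+q_{\theta'}(f_i,f_k)=q_{\theta+\theta'}(f_j,f_k)-(\cot\theta+\cot\theta')\Big(f_i-\frac{f_j\sin\theta'+f_k\sin\theta}{\sin(\theta+\theta')}\Big)^2.$$
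Here $\cot\theta+\cot\theta'>0$, because $\theta+\theta'<\pi$. So for $\Lambda'>\Lambda(t_1-)$, the right limit of $M-\Lambda'\|\cdot\|^2$ is again negative definite. ∎

The line $h+t$ lies in $\mathcal D$ exactly for $t>t_0$, where $t_0=\min_x\max_i(b_i(x)-h_i)$. As $t\downarrow t_0$, the polytope shrinks to a point $x_*$.

**Lemma 9.** *Let $0<p<1$. At regular times sufficiently close to $t_0$, we have $Q(f)\le\ell(f)^2/V+p\|f\|^2$ for all $f$.*

*Proof.* Centre the hyperboloid at $x_*$ and use $\vec x$ as coordinates. The Christoffel symbols vanish at $0$, and the volume density $(1+|\vec x|^2)^{-1/2}$ is log-concave on the unit ball. The Riemannian Hessian of $e^{pb_i}$ is
$$pe^{pb_i}\big(|v|^2-(1-p)\,db_i(v)^2\big),$$
which is positive definite. So all the functions $e^{pb_i}$ are convex in these coordinates on a small ball around $0$.

While the polytope lies in that ball, Prékopa's theorem shows that $\log V$ is locally concave in the variables $e^{ph_i}$. Along the segment $\tau\mapsto e^{ph_i}(1+p\tau f_i)$ we have $V'=\ell(f)$ and $V''=Q(f)-p\|f\|^2$ at $\tau=0$. The claim follows. ∎

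**Proof of the concavity statement in Theorem 1.** Take $c=c_*+\varepsilon V^{-2}$ with $\varepsilon>0$. By (7) and the isoperimetric inequality,
$$\frac{dc}{dV}+\Big(1+\frac1m\Big)c^2\ge\frac m{A_r^2}\ge\frac m{A^2}.$$
So the first line of (8) is nonpositive. If $0<\Lambda<1$, the last bracket in (8) is at most $(1-\frac1m)+1-m\le0$, because $\dot a_i\ge ma_i$. Therefore $\dot\Lambda\le0$ almost everywhere on $\{0<\Lambda<1\}$.

Fix $0<p<1$. Near $t_0$ we have $c\ge1/V$, so $\Lambda\le p$ there by Lemma 9. By Lemmas 5 and 8, $\Lambda\le p$ at all regular times. Letting $p,\varepsilon\to0$ gives
$$Q\le c_*\ell^2\quad\text{at every generic regular point.} \tag{10}$$
These points have full measure in $\mathcal D$, and $r(P(h))$ is $C^{1,1}_{\rm loc}$. Hence $r(P(h))$ is concave on $\mathcal D$. Replacing $h$ by $h+t$ and letting $t\downarrow0$ extends this to all $h$ with $P(h)\ne\emptyset$.

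Now let $u_\lambda=(1-\lambda)u_0+\lambda u_1$, with $K[u_0]$ and $K[u_1]$ nonempty. By the Lindelöf property, countably many directions $\xi_i$ suffice to define $K[u_\lambda]$. Let $P_N(u)\supset K[u]$ be the polytope defined by the first $N$ of them. Then
$$r(P_N(u_\lambda))\ge(1-\lambda)r(K[u_0])+\lambda r(K[u_1]).$$
The compact sets $P_N(u_\lambda)$ decrease to $K[u_\lambda]$, which proves concavity. ∎

**First variation.** From now on $P_N(u)$ refers to a fixed dense sequence of directions, so that $P_N(u)\downarrow K[u]$ for continuous $u$. Integrate the identities $\partial_iV=a_i$ and the inequalities $\dot a_i\ge ma_i$, and let $N\to\infty$. For continuous $u,f$, as long as the sets involved are bodies, we get
$$\frac d{d\tau}|K[u+\tau f]|=\int f\,dS_{K[u+\tau f]},\qquad |\partial K[u+t]|\ge e^{mt}|\partial K[u]|\quad(t\ge0). \tag{11}$$
Differentiating (1) at $\lambda=0$ yields **Minkowski's inequality**
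$$\int(u_L-u_K)\,dS_K\ \ge\ A_{r(K)}\big(r(L)-r(K)\big). \tag{12}$$
By concavity, equality in (12) implies equality in (1).

## 5. The equality cases

In this section $c=c_*$, so that $M\le0$. All polytopes are generic and regular, with any number of facets.

Polytopes close to a fixed body contain a fixed ball and lie in another fixed ball. By (3) there are therefore uniform constants such that, for indices of nonempty facets,
$$\rho_{ij}\ge\rho_0>0,\qquad C^{-1}\le\rho_{ij}|\xi_i-\xi_j|\le C. \tag{13}$$

**Lemma 10.** *Let polytopes $P_k$ converge to a body $K$. Suppose there are vectors $f=f^{(k)}$ with $\|f\|=1$ such that $\ell(f)$, $E^+(f)$ and $M(f)$ all tend to $0$. Then $K$ is a lens.*

*Proof.* By (5), $E^-(f)\to m$. Define measures on $\mathbb H^n\times S^m$, on $\mathbb H^n\times S^m\times S^m$ and on $S^m$ by
$$\sigma_k=\sum_if_i^2\,\mathcal H^m|_{F_i}\otimes\delta_{\xi_i},$$
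$$\nu_k=\sum_{i\ne j}\rho_{ij}(f_i-f_j)^2\,\mathcal H^{m-1}|_{F_i\cap F_j}\otimes\delta_{\xi_i}\otimes\delta_{\xi_j},\qquad \zeta_k=\sum_ia_if_i\delta_{\xi_i}.$$
Their total variations and supports are bounded. Pass to a subsequence with weak limits $\sigma,\nu,\zeta$. The measure $\sigma$ is a probability measure on
$$G=\{(x,\xi):x\in K,\ b_\xi(x)=u_K(\xi)\}.$$
If $(x,\xi,\xi')\in\operatorname{supp}\nu$, then both $(x,\xi)$ and $(x,\xi')$ lie in $G$.

*Step 1: at most one pair of distinct directions occurs in $\operatorname{supp}\nu$.* Let $\psi$ be Lipschitz on $S^m$, and put $\psi_i=\psi(\xi_i)$. By (13),
$$E^-(\psi^2f)\le C\big(E^-(f)+E^+(f)\big),$$
so $M(\psi^2f)$ is bounded. Cauchy–Schwarz for the nonnegative form $-M$ gives $M(f,\psi^2f)\to0$. Since $\ell(f)\to0$, also $Q(f,\psi^2f)\to0$. Now use the identity
$$Q(\psi f)-Q(f,\psi^2f)=\frac14\sum_{i<j}Q_{ij}\big[(f_i-f_j)^2-(f_i+f_j)^2\big](\psi_i-\psi_j)^2,$$
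where $Q_{ij}=\frac12e_{ij}(\rho_{ij}+\rho_{ij}^{-1})$. By (13), the terms containing $(f_i+f_j)^2$ are $O(E^+(f))$. Since $Q(\psi f)\le c_*\ell(\psi f)^2$, we obtain in the limit
$$\int(\psi(\xi)-\psi(\xi'))^2\,d\nu\le C\Big(\int\psi\,d\zeta\Big)^2.$$
So whenever $(x,\xi,\xi')\in\operatorname{supp}\nu$, the functional $\delta_\xi-\delta_{\xi'}$ vanishes on the kernel of $\zeta$, and is therefore a multiple of $\zeta$. At most one unordered pair $\{\xi_+,\xi_-\}$ of distinct directions can have this property.

If such a pair occurs, let $\Sigma_\pm$ be the corresponding supporting horospheres of $K$. Put $\Gamma=\Sigma_+\cap\Sigma_-$ and $Z=\Gamma\times\{\xi_+,\xi_-\}$. Otherwise put $Z=\emptyset$.

*Step 2: a divergence estimate.* Let $X(x,\xi)$ be a smooth vector field tangent to the horospheres centred at $\xi$. Write $\operatorname{div}X$ for its divergence along them, and put $X_{ij}=\langle X(\cdot,\xi_i),n_{ij}\rangle$. With $s=f_i+f_j$ and $d=f_j-f_i$, the divergence theorem on the facets gives
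$$\int\operatorname{div}X\,d\sigma_k=\sum_{i<j}\int_{F_i\cap F_j}\Big[\frac{s^2+d^2}4(X_{ij}+X_{ji})-\frac{sd}2(X_{ij}-X_{ji})\Big].$$
We have $n_{ij}+n_{ji}=(\nabla b_i+\nabla b_j)/\rho_{ij}$. Together with (13), this gives $|X_{ij}+X_{ji}|\le C_X/\rho_{ij}$.

So the $s^2$ terms are $O(E^+)$, and the $sd$ terms are $O(\sqrt{E^+E^-})$. Both tend to zero. The $d^2$ terms are bounded by the $\nu_k$-integral of
$$\min\Big\{C_X'|\xi-\xi'|^2,\ \rho_0^{-1}\big(|X(x,\xi)|+|X(x,\xi')|\big)\Big\}.$$
This function is continuous and vanishes when $\xi=\xi'$. Hence, with $C$ independent of $X$,
$$\Big|\int\operatorname{div}X\,d\sigma\Big|\le C\sup_Z|X|, \tag{14}$$
where the supremum is $0$ if $Z$ is empty.

*Step 3: $K$ is a lens.* On each horosphere take the Euclidean position field, based at the point nearest to the origin. Its divergence is $m$. Multiply it by cutoff functions of $\xi$ and apply (14). This shows that $Z\ne\emptyset$ and that $\sigma$ is carried by $\{\xi=\xi_+\}\cup\{\xi=\xi_-\}$.

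Say that the part $\sigma_+$ over $\xi_+$ is nonzero. It is a compactly supported measure on $\Sigma_+\cong\mathbb R^m$. By (14), its distributional gradient is a finite measure supported on the sphere $\Gamma$. So $\sigma_+$ has a density of bounded variation that is locally constant off $\Gamma$. This density must be a positive constant on the ball bounded by $\Gamma$. Therefore $\Gamma\subset K$.

After an isometry, the lens bounded by $\Sigma_\pm$ is $\{(x_0,x_1,x'):x_0+|x_1|\le\sqrt{1+\rho^2}\}$, and $\Gamma=\{x_1=0,\ |x'|=\rho\}$. On the lens $|x'|\le\rho$. So for every $\xi=(\xi_1,\xi')$,
$$e^{b_\xi}\le\sqrt{1+\rho^2}+\rho|\xi'|=\max_\Gamma e^{b_\xi}\quad\text{on the lens.}$$
Thus every horoball containing $\Gamma$ contains the lens. Hence $K$ equals the lens. ∎

**Proposition 11.** *If a body $K$ is neither a ball nor a lens, there is $\gamma>0$ such that $M\le-\gamma\|\cdot\|^2$ for all polytopes sufficiently close to $K$.*

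*Proof.* We work in a small neighbourhood of $K$, on which all constants are uniform. There $A-A_r$ is bounded below by a positive constant. By (7), so is the first bracket in (8).

Suppose $-1\le\Lambda\le0$, and let $f,g$ be as in Lemma 7. From $E^+(1)\le Q(1)\le c_*A^2$ we get
$$E^+(f)\le2E^+(g)+2c_*\ell^2.$$
From (5) and (13) we get
$$E^-(f)\le m+1+E^+(f),\qquad \sum\dot a_if_i^2\le m+E^+(f)+\rho_0^{-2}E^-(f).$$
So (8) implies
$$\dot\Lambda\le-\kappa_1\big(\ell^2+E^+(f)\big)+C|\Lambda|\big(1+E^+(f)\big)$$
for some $\kappa_1>0$. By Lemma 10, after shrinking the neighbourhood, $\ell^2+E^+(f)+|\Lambda|\ge\kappa_2>0$. Hence there are $\gamma_0,\kappa_3>0$ such that $\dot\Lambda\le-\kappa_3$ almost everywhere on $\{\Lambda\ge-\gamma_0\}$.

By the contraction estimate of Section 2, there is $T>0$ such that, whenever $P(h)$ is sufficiently close to $K$, the polytopes $P(h+t)$ with $-T\le t\le0$ all lie in this neighbourhood. Since $\Lambda\le0$ and $\Lambda$ has no upward jumps, we conclude that $\Lambda\le-\min(\gamma_0,\kappa_3T)$ at $h$. ∎

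**Proof of the equality statement in Theorem 1.** Equality is clear for $K=L$ and for concentric balls. For two translated lenses, the combination is contained in an intermediate translate, so equality holds by (1).

Conversely, suppose equality holds and $K\ne L$. Put $f=u_L-u_K$, $u_\lambda=u_K+\lambda f$ and $K_\lambda=K[u_\lambda]$. By concavity, $r(K_\lambda)$ is affine on $[0,1]$.

Suppose some $K_{\lambda_0}$ with $0<\lambda_0<1$ is neither a ball nor a lens. For large $N$, Proposition 11 gives
$$\frac{d^2}{d\lambda^2}\,r(P_N(u_\lambda))\le-\gamma'\int f^2\,dS_{P_N(u_\lambda)}$$
in the sense of distributions, on a fixed interval around $\lambda_0$ and with a fixed $\gamma'>0$. Indeed, this holds on almost every nearby parallel segment in $\mathbb R^N$, and hence on this segment by continuity.

Letting $N\to\infty$ shows that $f=0$ on $\operatorname{supp}S_{K_{\lambda_0}}$. By (2), both $K$ and $L$ are then contained in $K_{\lambda_0}$. Since $r(K_{\lambda_0})$ is a proper convex combination of $r(K)$ and $r(L)$, the three bodies coincide. This is a contradiction.

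Balls and lenses form disjoint closed classes of bodies. So the $K_\lambda$, $0\le\lambda\le1$, are either all balls or all lenses.

If they are balls, let $x,z,y$ be the centres of $K_0,K_{1/2},K_1$. By (2), $2b_\xi(z)=b_\xi(x)+b_\xi(y)$ for all $\xi$. If $w$ is the midpoint of $x$ and $y$, convexity gives $b_\xi(w)\le b_\xi(z)$ for all $\xi$, so $w=z$. A Busemann function is strictly convex on every geodesic that does not end at its ideal point. Hence $x=y$.

If they are lenses, let $P(h)$, $h\in\mathbb R^2$, denote the lenses with the same ideal points as $K_{1/2}$. Let $h^0,h^1$ be the values of $u_K,u_L$ at these two points. By (2), $K_{1/2}=P(\frac12(h^0+h^1))$. Since $K\subset P(h^0)$ and $L\subset P(h^1)$, concavity forces $K=P(h^0)$, $L=P(h^1)$ and $M(h^1-h^0)=0$.

For lenses $\Lambda\equiv0$, because translation along the axis preserves volume. Since $A>A_r$, (8) now gives $\ell(h^1-h^0)=0$. The two facets have equal area, so $h^1-h^0$ is a multiple of $(1,-1)$. This corresponds to a translation along the axis. ∎

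## 6. Proof of Theorem 2

Write $|\mu|=\mu(S^m)$.

**Necessity.** Suppose that $\mu=S_K$ has an atom at $\xi_0$ of mass at least $|\mu|/2$. Let $f=-1$ at $\xi_0$ and $f=1$ elsewhere. Moving a point of $K$ a distance $t$ towards $\xi_0$ shows that $K[u_K+tf]\ne\emptyset$ for all $t\ge0$. The volume radius of this set is concave and nonnegative on $[0,\infty)$, and hence nondecreasing.

So $L=K[u_K+f]$ is a body with
$$r(L)\ge r(K),\qquad \int(u_L-u_K)\,dS_K\le\int f\,d\mu\le0.$$
By (12), $r(L)=r(K)$ and equality holds in (1). Also $L\ne K$, because $u_L(\xi_0)<u_K(\xi_0)$. By Theorem 1, $K$ is a lens, so $\mu$ consists of two equal atoms.

**Existence.** In case 2, take a lens with the appropriate value of $\rho$. In case 1 we use the variational method of Minkowski and Alexandrov. Consider
$$\beta(x)=\int b_\xi(x)\,d\mu(\xi),$$
the function that defines the conformal barycentre [DE]. It is strictly convex, because $\mu$ is not carried by two points. Its asymptotic slope along a ray ending at $\xi$ is $|\mu|-2\mu(\{\xi\})>0$. So it has compact sublevel sets, and it attains its minimum $s_0$ at a unique point.

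For $s>s_0$, maximize $r(K)$ over bodies with $\int u_K\,d\mu\le s$. Such bodies exist, and they all lie in $\{\beta\le s\}$. By Blaschke's selection theorem there is a maximizer $K_s$. Put $R(s)=r(K_s)$.

For continuous $f$ with $\int f\,d\mu=0$, the bodies $K[u_{K_s}+\tau f]$ are admissible for small $|\tau|$. By (11), $\int f\,dS_{K_s}=0$. Thus $S_{K_s}$ is a multiple of $\mu$, and it remains to arrange that $|\partial K_s|=|\mu|$.

By Theorem 1, $R$ is concave. Also $R(s+t|\mu|)\ge r(K[u_{K_s}+t])$ for small $|t|$, with equality at $t=0$. A concave function touched from below by a differentiable function is differentiable at that point. So $R$ is differentiable everywhere, hence $C^1$, and
$$|\partial K_s|=|\mu|\,A_{R(s)}R'(s)$$
is continuous in $s$. This area tends to $0$ as $s\downarrow s_0$, because $K_s$ shrinks to a point. It tends to $\infty$ as $s\to\infty$, because $R(s)\to\infty$. So it equals $|\mu|$ for some $s$.

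**Uniqueness.** Let $S_K=S_L=\mu$. We may assume that $\int(u_L-u_K)\,d\mu=t|\mu|$ with $t\ge0$. Applying (12) at $L$ and at $K$ gives
$$|K[u_K+t]|\le|L|,\qquad |K[u_L-t]|\le|K|.$$
If $t>0$, then (11) and monotonicity of area give
$$t|\mu|<|K[u_K+t]|-|K|\le|L|-|K|\le|L|-|K[u_L-t]|\le t|\mu|,$$
which is impossible. So $t=0$, $|K|=|L|$, and equality holds in (12). By Theorem 1, either $K=L$ or the two bodies are translated lenses. ∎

## 7. Horocyclic sums and $p$-sums

**Proof of Theorem 3.** For $x\ne y$, the admissible arcs from $x$ to $y$ correspond continuously to vectors $\kappa$ at $x$ that are normal to the geodesic $xy$ and satisfy $|\kappa|\le1$. The length of $\kappa$ is the curvature, and its direction is the side on which the arc lies. Let $z(x,y,\kappa)$ be the $\lambda$-point of this arc. All these arcs have length at most $2\sinh(d(x,y)/2)$.

In the upper half-space model with $\xi=\infty$, the Euclidean segment from $x$ to $y$ is an admissible arc. Let $\kappa(x,y,\xi)$ be its vector. Along this segment $b_\xi$ is an affine function of hyperbolic arclength, so
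$$b_\xi\big(z(x,y,\kappa(x,y,\xi))\big)=(1-\lambda)b_\xi(x)+\lambda b_\xi(y). \tag{15}$$

Let $q$ be an interior point of $(1-\lambda)K+\lambda L$. Choose $\varepsilon>0$ such that $b_\xi(q)\le(1-\lambda)u_K(\xi)+\lambda u_L(\xi)-\varepsilon$ for all $\xi$. In the model with $\xi=\infty$, the set $K\cap\{b_\xi\ge u_K(\xi)-\varepsilon\}$ is a Euclidean convex body. Let $x(\xi)$ be its Euclidean centroid. This is well defined, since the model is unique up to similarity, and it is continuous in $\xi$. Define $y(\xi)\in L$ in the same way.

By convexity, $x$ and $y$ extend to continuous maps from the closed unit ball $\bar B^n$ into $K$ and $L$. For $w=s\xi\in\bar B^n$, with $0\le s\le1$, put
$$\Phi(w)=z\big(x(w),y(w),s\,\kappa(x(w),y(w),\xi)\big),$$
and put $\Phi(w)=x(w)$ if $x(w)=y(w)$. Then $\Phi:\bar B^n\to[K:L]_\lambda$ is continuous. By (15), $b_\xi(\Phi(\xi))\ge b_\xi(q)$ for all $\xi\in S^m$.

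Suppose that $\Phi$ omits $q$. Send each $w$ to the ideal endpoint of the ray from $q$ through $\Phi(w)$. By Brouwer's theorem this map has a fixed point $\xi\in S^m$. Then $\Phi(\xi)$ lies on the ray from $q$ to $\xi$, so $b_\xi(\Phi(\xi))<b_\xi(q)$, a contradiction.

Thus the compact set $[K:L]_\lambda$ contains the interior of the body $(1-\lambda)K+\lambda L$, and hence the whole body. ∎

**Proof of Corollary 4.** Put
$$\lambda=\frac{be^{p\,r(L)}}{ae^{p\,r(K)}+be^{p\,r(L)}},\qquad \delta=\frac1p\Big((1-\lambda)\log\frac a{1-\lambda}+\lambda\log\frac b\lambda\Big).$$
Since $a,b\ge1$, we have $\delta>0$. By concavity of the logarithm,
$$\tfrac1p\log(ae^{pu}+be^{pv})\ge(1-\lambda)u+\lambda v+\delta\qquad(u,v\in\mathbb R),$$
with equality at $(u,v)=(r(K),r(L))$. So the $p$-sum contains $K[u_\lambda+\delta]$, where $u_\lambda=(1-\lambda)u_K+\lambda u_L$.

By (11) and the isoperimetric inequality, $\frac d{dt}r(K[u_\lambda+t])\ge1$. Theorem 1 now gives
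$$r(a\cdot K+_pb\cdot L)\ge(1-\lambda)r(K)+\lambda r(L)+\delta=\tfrac1p\log\big(ae^{p\,r(K)}+be^{p\,r(L)}\big).$$
Equality forces $K[u_\lambda]$ to be a ball and forces equality in (1). Hence $K$ and $L$ are concentric balls. The converse is immediate. ∎
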